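# The Deligne–Langlands classification in good characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the simple modules of equal-parameter affine Hecke algebras of every type over an algebraically closed field of good characteristic, for every value of the parameter $q$. As in the theorem of Kazhdan and Lusztig, the explicit classification assumes a simply connected derived group. For $q\ne1$ the simple modules are indexed by the Deligne–Langlands parameters with nilpotent singular support. The decomposition matrix from characteristic zero is square and unitriangular, and parity sheaves compute its entries. This classifies the Iwahori-spherical modular representations of split $p$-adic groups at good primes with $q\not\equiv1$, including non-banal ones.

## 1. Introduction

Let $G$ be a connected complex reductive group, with a maximal torus and Borel subgroup $T\subset B$. Let $X$ be the character lattice, $\Phi$ the set of roots and $W$ the Weyl group. The roots of $B$ are positive, with simple roots $\alpha_i$ and simple reflections $r_i$.

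For a commutative ring $\Lambda$ and $q\in\Lambda^\times$, the affine Hecke algebra $H_\Lambda=H_\Lambda(G,q)$ is generated by $\Lambda[X]=\bigoplus_\lambda\Lambda\theta_\lambda$ and elements $T_i$. The $T_i$ satisfy the braid relations and
$$(T_i+1)(T_i-q)=0,\qquad T_if-r_i(f)T_i=(q-1)\frac{f-r_i(f)}{1-\theta_{-\alpha_i}}\quad(f\in\Lambda[X]).$$
Over an algebraically closed field, every simple module is finite-dimensional. Its $\Lambda[X]$-weights lie in one orbit $Ws\subset T(\Lambda)=\operatorname{Hom}(X,\Lambda^\times)$. We say that a module with weights in $Ws$ has *central character $s$*.

### Previous results

- Over $\mathbb C$, with $G_{\rm der}$ simply connected, Kazhdan and Lusztig [KL] classified the simple modules when $q$ is not a root of unity; see also [CG]. Xi [Xi] showed that their classification holds whenever $q$ is not a root of the Poincaré polynomial of $W$.
- The classification over $\mathbb C$ at all roots of unity was announced by Grojnowski [Gr] and proved by Liu [Li].
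- In positive characteristic, Ariki and Mathas [AM] gave the classification for $GL_n$, proving a conjecture of Vignéras.
- In general type and arbitrary characteristic, He [He] recently determined the kernel of the trace map on the compact cocenter. For semisimple root data with $|W|$ invertible, this gives the dimension of the rigid quotient of the Grothendieck group. He describes understanding the classification at roots of unity and in positive characteristic as a major problem.
- Luo, Xu and Yang [LXY] extended the Kazhdan–Lusztig classification to their affine $q$-Schur algebras, over $\mathbb C$ and away from roots of unity, assuming the presence of a regular orbit.

To my knowledge, no classification in positive characteristic was known for general $G$. This paper gives one at all good primes. Recall that the bad primes are $2$ outside type $A$, also $3$ in exceptional types, and also $5$ in type $E_8$.

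### Results

Throughout, $k$ is algebraically closed of characteristic $\ell>0$. Let $\mathcal O$ be its ring of Witt vectors and $K$ an algebraic closure of $\operatorname{Frac}\mathcal O$.

If $q=1$, then $H_k=k[X\rtimes W]$. By Clifford theory, its simple modules with central character $s$ correspond to the simple $k[\operatorname{Stab}_W(s)]$-modules. We therefore fix
$$q\in k^\times\setminus\{1\},\qquad s\in T(k).$$
We regard $q$ and $s$ as defined over $\mathcal O$ through the Teichmüller embedding $k^\times\to\mathcal O^\times$. Thus a root of unity lifts to a root of unity of the same order.

A finite-dimensional $H_K$-module $L$ with central character $s$ has a stable lattice over a finite extension of $\mathcal O$. The class $[\bar L]$ of its reduction is well defined. The *decomposition matrix at $s$* has entries $[\bar L:D]$, where $L$ and $D$ run over the simple modules with central character $s$ over $K$ and $k$.

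We call a matrix *unitriangular* if it is **square** and, after its rows and columns are reordered, triangular with diagonal entries $1$.

**Theorem A.** *Suppose $\ell$ is good for $G$ and does not divide $|\pi_1(G_{\rm der})|$. Then the decomposition matrix at $s$ is unitriangular. In particular, there is a unique bijection $L\mapsto D_L$ between the simple modules with central character $s$ over $K$ and over $k$ such that $D_L$ occurs in $\bar L$ for every $L$.*

The prime $\ell$ may divide $|W|$, and $q$ may be a root of the Poincaré polynomial.

To make the classification explicit, suppose $G_{\rm der}$ is simply connected. The subgroup of $k^\times$ generated by $q$ and the values of $s$ embeds in $\mathbb C^\times$. Choose an embedding, and so regard $s$ as an element of the complex torus $T$. By Steinberg's theorem, $G_0=Z_G(s)$ is connected, with Weyl group $\operatorname{Stab}_W(s)$. Put
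$$\mathfrak g_{\pm1}=\bigoplus_{\alpha(s)=q^{\pm1}}\mathfrak g_\alpha,\qquad N=\{x\in\mathfrak g_1: x\text{ is nilpotent}\}.$$
For $x\in N$, let $A(x)=\pi_0(Z_{G_0}(x))$. Let $\mathcal B^s_x$ be the variety of Borel subgroups that contain $s$ and whose Lie algebra contains $x$. None of these objects depends on the chosen embedding.

Let $P(s,q)$ be the set of $G_0$-conjugacy classes of pairs $p=(x,\rho)$, with $x\in N$ and $\rho\in\operatorname{Irr}A(x)$, such that:

1. $\rho$ occurs in $H^*(\mathcal B_x^s)$;
2. the singular support of the corresponding intersection complex $\mathrm{IC}_p$, a subset of $T^*\mathfrak g_1=\mathfrak g_1\times\mathfrak g_{-1}$, consists of pairs of nilpotent elements.

The coefficients here are $\overline{\mathbb Q}$, which we embed in $K$ and in $\mathbb C$. Condition 2 is automatic if $q$ has infinite order. Write $p<p'$ if the orbit of $p$ lies in the boundary of the orbit of $p'$.

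**Theorem B.** *Suppose $G_{\rm der}$ is simply connected and $\ell$ is good. The simple modules with central character $s$ over $K$ and over $k$ can be labelled bijectively as $L_p$ and $D_p$, with $p\in P(s,q)$, so that*
$$[\bar L_p]=[D_p]+\sum_{p'>p}d_{pp'}[D_{p'}].$$
*The integer $d_{pp'}$ is the total multiplicity of shifts of $\mathrm{IC}_p$ in $K\otimes\mathcal E_{p'}$, where $\mathcal E_{p'}$ is the parity sheaf over $\mathcal O$ constructed in §4.*

The proof has two parts. In §§3–4, parity sheaves show that the modular simple modules are indexed by a subset of $P(s,q)$. The remaining difficulty is that a parameter could disappear modulo $\ell$. We exclude this in §5 by a trace argument. A virtual module with zero reduction must vanish on all proper Levi subalgebras and on all extended parahoric subalgebras, and these span the cocenter. Applications are in §6.

## 2. Reductions

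A unitriangular matrix has exactly one matching of rows with columns that uses only nonzero entries. This gives the uniqueness in Theorem A.

**Lemma 2.1.** *Let a finite group $\Gamma$ of order prime to $\ell$ act on an $\mathcal O$-algebra $\mathcal A$. Let $\mathcal L$ be a finite $\Gamma$-stable set of finite-dimensional simple $\mathcal A_K$-modules admitting lattices. Let $\mathcal D$ be the set of composition factors of their reductions. If the decomposition matrix for $(\mathcal L,\mathcal D)$ is unitriangular, then so is the one for the simple $\mathcal A\rtimes\Gamma$-modules lying over $\mathcal L$ and $\mathcal D$.*

*Proof.* The matching $L\mapsto D_L$ is unique, so it is $\Gamma$-equivariant. The relations "$L'\le L$ if $D_{L'}$ occurs in $\bar L$" generate a $\Gamma$-invariant partial order on $\mathcal L$. It descends to the set of orbits.

Fix $L$, and let $\Gamma'$ be the common stabilizer of $L$ and $D_L$. Put $n=|\Gamma'|$. The obstruction to extending $L$ is represented by a cocycle with values in $\mu_n$. Hence $L$ extends to a module $\tilde L$ over $\mathcal A\rtimes\tilde\Gamma$, where $\tilde\Gamma$ is a central extension of $\Gamma'$ by $\mu_n$, and $\mu_n$ acts by its tautological character.

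Since $[\bar L:D_L]=1$, the reduction of $\tilde L$ has exactly one composition factor $\tilde D$ lying over $D_L$. Its restriction to $\mathcal A_k$ is isotypic, and therefore equals $D_L$.

The order of $\tilde\Gamma$ is prime to $\ell$, so reduction $U\mapsto\bar U$ is a bijection on its irreducible representations. By Clifford theory, the simple modules lying over $L$ and over $D_L$ are respectively
$$\operatorname{Ind}_{\mathcal A\rtimes\Gamma'}^{\mathcal A\rtimes\Gamma}(\tilde L\otimes U)\quad\text{and}\quad\operatorname{Ind}_{\mathcal A\rtimes\Gamma'}^{\mathcal A\rtimes\Gamma}(\tilde D\otimes\bar U).$$
Here $U$ runs over the irreducible representations on which $\mu_n$ acts by the inverse tautological character. The reduction of the first module contains the second once. All its other factors lie over strictly smaller orbits. ∎

Say that $G$ *has property* (U) if its decomposition matrix is unitriangular at every $s$.

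**Lemma 2.2.**

(a) *Every decomposition matrix for $G$ equals one for $G_{\rm der}$, and conversely.*

(b) *Property* (U) *is preserved by direct products.*

(c) *It suffices to prove Theorem A when $G_{\rm der}$ is simply connected.*

*Proof.* (a) The elements $\theta_\lambda$ with $\lambda\in X^W$ are central, and
$$H(G_{\rm der})=H(G)/(\theta_\lambda-1:\lambda\in X^W).$$
The map $X^W\to X/\mathbb Z\Phi$ is injective and $k^\times$ is divisible. So some character $z:X/\mathbb Z\Phi\to k^\times$ agrees with $s$ on $X^W$.

The rule $\theta_\lambda\mapsto z(\lambda)\theta_\lambda$, $T_i\mapsto T_i$ defines an automorphism over $\mathcal O$. Twisting reduces us to the case where $s$ is trivial on $X^W$. The simple modules with central character $s$ then factor through $H(G_{\rm der})$.

(b) Simple modules are outer tensor products, so the decomposition matrix is a Kronecker product.

(c) Choose a central isogeny $\tilde G\to G$ of degree $|\pi_1(G_{\rm der})|$ with $\tilde G_{\rm der}$ simply connected. This amounts to choosing a complement to the torsion in $\pi_1(G)$. Let $\tilde X\supset X$ be the character lattice for $\tilde G$.

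The group $\Gamma=\operatorname{Hom}(\tilde X/X,\mathcal O^\times)$ acts on $H_{\mathcal O}(\tilde G)$ by the twists in (a), with fixed algebra $H_{\mathcal O}(G)$. Conjugation by the units $\theta_\lambda$ permutes the primitive idempotents of $\mathcal O[\Gamma]$ transitively. Therefore
$$H_{\mathcal O}(\tilde G)\rtimes\Gamma\cong\operatorname{Mat}_{|\Gamma|}(H_{\mathcal O}(G)).$$
All preimages of $s$ in $\tilde T(K)$ are Teichmüller points, because $\ell\nmid|\Gamma|$. Apply Lemma 2.1 to the simple modules with these central characters. ∎

Call $G$ *standard* if it is a product of general linear groups and simply connected simple groups not of type $A$. Every simply connected semisimple group is the derived group of a standard group.

The identification in (a) also preserves $P(s,q)$: the orbits are unchanged, and central elements act trivially on $\mathcal B^s_x$. It therefore suffices to prove both theorems for standard groups. For other groups, the parity sheaves in Theorem B are those of a standard group with the same derived group.

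**In §§3–4, $G$ is standard and $\ell$ is good.**

## 3. A graded model over $\mathcal O$

This section adapts ideas from [Lu], [BK], [VV] and [Sa]. We give the proofs because we need them integrally and in every type.

Let $S=\operatorname{Sym}_{\mathcal O}(X\otimes\mathcal O)$, with $X$ in degree $2$. Put
$$\mathbb P=\bigoplus_{t\in Ws}S1_t,\qquad w(f1_t)=w(f)1_{wt}\quad(w\in W).$$
Let $R\subset\operatorname{End}_{\mathcal O}(\mathbb P)$ be the algebra generated by multiplication by $\mathbb P$ and by the operators
$$\sigma_{i,t}=\begin{cases}\alpha_i^{-1}1_t(r_i-1)&\text{if }\alpha_i(t)=1,\\ \alpha_i1_tr_i&\text{if }\alpha_i(t)=q,\\ 1_tr_i&\text{otherwise.}\end{cases}$$

### The convolution algebra

Let $Y=\{(x,B'):x\in N,\ B'\in\mathcal B_x^s\}$, and let $\pi:Y\to N$ be the projection, which is proper. The components of $Y$ are indexed by $t\in Ws$. If $t=u^{-1}s$ and $\mathfrak n$ is the nilradical of $\operatorname{Lie}B$, then
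$$Y_t=G_0\times^{G_0\cap{}^uB}(\mathfrak g_1\cap{}^u\mathfrak n).$$
In particular $Y$ is smooth. Restriction to the point $(0,{}^uB)$, followed by $u^{-1}$, identifies $H^*_{G_0}(Y_t,\mathcal O)$ with $S$. Thus $H^*_{G_0}(Y,\mathcal O)=\mathbb P$.

Let $\mathcal S=\pi_*\underline{\mathcal O}_Y$ be the derived direct image of the constant sheaf. The formal argument of [CG, §8.6] gives an algebra isomorphism
$$E:=\operatorname{Hom}^*_{G_0}(\mathcal S,\mathcal S)\cong H_*^{G_0}(Y\times_NY,\mathcal O),$$
where the right side is Borel–Moore homology under convolution. This graded algebra acts on $\mathbb P$.

**Proposition 3.1.** *The action is faithful and has image $R$. Each $1_tR$ is a free left $S$-module with a homogeneous basis indexed by $W$.*

*Proof.* Let $Z_{t,w}\subset Y_t\times_NY$ be the locus where the two Borel subgroups have relative position $w$. After conjugating, we may compute with $s=t$.

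Put $I(w)=\Phi^+\cap w\Phi^-$. The fixed locus $(BwB/B)^t$ is a single $(G_0\cap B)$-orbit. It is an affine space whose weights are the $\alpha\in I(w)$ with $\alpha(t)=1$. Hence
$$Z_{t,w}=G_0\times^{G_0\cap B\cap{}^wB}(\mathfrak g_1\cap\mathfrak n\cap{}^w\mathfrak n).$$
Its equivariant homology is even, and is free over $S$ on the fundamental class. The long exact sequences of the stratification now show that the classes $b_{t,w}=[\overline{Z_{t,w}}]$ form an $S$-basis of $1_tE$.

Since $q\ne1$, the weight zero does not occur in $\mathfrak g_1$. So the $T$-fixed points of $Y$ are the points $(0,{}^yB)$. By the localization formula, $b_{t,w}$ acts as
$$1_t\sum_{y\le w}c_y\,y,\qquad c_y\in\operatorname{Frac}S.$$
The leading coefficient is the Euler class of the tangent space of $Y_t$ at $(0,B)$, divided by that of $Z_{t,w}$ at $(0,B,{}^wB)$:
$$c_w=\prod_{\alpha\in I(w),\ \alpha(t)=q}\alpha\ \Big/\prod_{\alpha\in I(w),\ \alpha(t)=1}\alpha.\tag{1}$$
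The operators $1_ty$ are linearly independent over $\operatorname{Frac}S$, and $c_w\ne0$. So the action is faithful.

We claim that $b_{t,r_i}=\sigma_{i,t}$. If $\alpha_i(t)\ne1$, then $Z_{t,r_i}$ is closed and the claim follows from (1). If $\alpha_i(t)=1$, its closure is a $\mathbb P^1$-bundle over $Y_t$. The fibre has tangent weights $-\alpha_i$ at $B$ and $\alpha_i$ at ${}^{r_i}B$, and localization again gives the claim. Thus $R\subset E$.

For a reduced expression $w=r_{i_1}r_{i_2}\cdots$, consider the product $\sigma_{i_1,t}\,\sigma_{i_2,r_{i_1}t}\cdots$. It involves only elements $y\le w$. Its leading coefficient is (1), because $I(w)=\{\alpha_{i_1},r_{i_1}\alpha_{i_2},\dots\}$. It therefore lies in $b_{t,w}+\sum_{y<w}Sb_{t,y}$. By induction on $w$, every $b_{t,w}$ lies in $R$. ∎

### Comparison with the Hecke algebra

The exponential map is not defined over $\mathcal O$. We replace it by a quasi-logarithm, following an idea of Bardsley and Richardson [BR]. Let $\hat S$ be the completion of $S$ with respect to its grading, and let $I\subset\mathcal O[X]$ be the augmentation ideal.

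**Lemma 3.2.** *There is a $W$-equivariant isomorphism of augmented $\mathcal O$-algebras $\iota:\mathcal O[X]^\wedge_I\to\hat S$. It satisfies $\iota(\theta_\alpha-1)\in\alpha\hat S^\times$ for every root $\alpha$.*

*Proof.* We may treat each factor of $G$ separately. Let $\Pi$ be the set of weights of the vector representation in classical types, and the set of roots in exceptional types. Consider the form
$$(y,y')\mapsto\sum_{\mu\in\Pi}\langle\mu,y\rangle\langle\mu,y'\rangle$$
on the cocharacter lattice.

Its discriminant is $1$ for $GL_n$ and a power of $2$ in types $B,C,D$. In types $G_2,F_4,E_6,E_7,E_8$, it is respectively $8,18,24,36,60$ times a form of discriminant $3,4,3,2,1$. So the form is perfect over $\mathcal O$.

For $\lambda\in X\otimes\mathcal O$, define $\lambda^*$ by $\sum_\mu\langle\mu,\lambda^*\rangle\mu=\lambda$. The linear map
$$\lambda\mapsto\sum_{\mu\in\Pi}\langle\mu,\lambda^*\rangle(\theta_\mu-1)$$
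is $W$-equivariant and induces the identity $X\otimes\mathcal O\to I/I^2$. It extends to an isomorphism $\hat S\to\mathcal O[X]^\wedge_I$. Let $\iota$ be the inverse.

Finally, consider the ideal generated by all $f-r_\alpha(f)$, where $r_\alpha$ is the reflection in $\alpha$. Since $G_{\rm der}$ is simply connected, some $\lambda\in X$ has $\langle\lambda,\alpha^\vee\rangle=1$. So this ideal is $(\theta_\alpha-1)$ in $\mathcal O[X]^\wedge_I$ and $(\alpha)$ in $\hat S$. By equivariance, $\iota$ matches the two ideals. ∎

Let $Z=\mathcal O[X]^W$, a central subalgebra of $H_{\mathcal O}$. Let $\mathfrak m$ be the kernel of evaluation $Z\to\mathcal O$ at $s$, and let $\hat H$ be the $\mathfrak m$-adic completion of $H_{\mathcal O}$.

**Proposition 3.3.** *There is an isomorphism $\hat H\cong\prod_nR_n$. Over $K$ and over $k$, it identifies the finite-dimensional $H$-modules with central character $s$ with the finite-dimensional $R$-modules on which $S_{>0}$ acts nilpotently. These identifications commute with reduction.*

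*Proof.* The points $t\in Ws$ are distinct modulo $\ell$. So their ideals in $\mathcal O[X]$ are pairwise comaximal. Their intersection is the radical of $\mathfrak m\mathcal O[X]$. Therefore
$$\theta_\lambda\mapsto\sum_t\lambda(t)\,\iota(\theta_\lambda)1_t$$
identifies the $\mathfrak m$-adic completion of $\mathcal O[X]$, equivariantly, with $\hat{\mathbb P}=\bigoplus_t\hat S1_t$.

The algebra $H_{\mathcal O}$ acts faithfully on $\mathcal O[X]$ in its polynomial representation, where
$$T_i-q=\frac{q-\theta_{\alpha_i}}{\theta_{\alpha_i}-1}(1-r_i).$$
Completion is flat over $Z$, so $\hat H$ acts faithfully on $\hat{\mathbb P}$.

The difference of two distinct Teichmüller elements is a unit. Hence, by Lemma 3.2, the $t$-component of the displayed fraction is a unit times $\alpha_i^{-1}$, $\alpha_i$ or $1$, according as $\alpha_i(t)$ is $1$, $q$ or neither. In every case,
$$1_t(T_i-q)\in\hat S^\times\sigma_{i,t}+\hat S1_t.$$
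So $\hat H$ is generated by $\hat{\mathbb P}$ and the $\sigma_{i,t}$. By Proposition 3.1, this algebra is $\bigoplus_{t,w}\hat Sb_{t,w}=\prod_nR_n$.

A module of the first kind is killed by a power of $\mathfrak m$. A module of the second kind is killed by $R_n$ for large $n$. The two conditions define the same topology on $\hat H$, which gives the identifications. They commute with reduction because the isomorphism is defined over $\mathcal O$. ∎

## 4. Parity sheaves

For $x\in N$ we have $[\mathfrak g,x]\cap\mathfrak g_1=[\operatorname{Lie}G_0,x]$. So $G_0x$ is open in $Gx\cap\mathfrak g_1$, and $N$ has finitely many $G_0$-orbits. We use three known results.

**(I) Fibres** [DLP, Theorem 3.9]. If $x$ is nilpotent and $s$ is semisimple with $\operatorname{Ad}(s)x\in\mathbb C^\times x$, then $H_*(\mathcal B_x^s,\mathbb Z)$ is torsion-free and vanishes in odd degrees.

**(II) Parity complexes** [JMW, §2.1 and Theorem 2.12]. Suppose that, on each orbit, the equivariant Ext groups between $\mathcal O$-free local systems are free and vanish in odd degrees. Then:

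- every parity complex is a finite sum of indecomposable ones, with local endomorphism rings;
- an indecomposable parity complex is supported on the closure of a single orbit;
- its restriction to that orbit is a shift of an indecomposable free local system, and this restriction determines it.

**(III) Characteristic zero.** The complex $K\otimes\mathcal S$ is a sum of shifts of simple perverse sheaves. Those that occur are exactly the $\mathrm{IC}_p$ with $p\in P(s,q)$.

For $q$ of infinite order, (III) is the theorem of Kazhdan–Lusztig and Ginzburg [CG, §§8.6–8.8]. For $q$ of finite order $e$, it is Grojnowski's theorem as proved by Liu [Li]. To apply it when $s$ has infinite order, replace $G$ by $Z_G(s^e)$. This leaves $G_0$ and $\mathfrak g_{\pm1}$ unchanged and only removes repeated copies of the $Y_t$. We use the description of the summands only to name the parameters; Theorem A does not depend on it.

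We first verify the hypothesis of (II).

**Lemma 4.1.** *Let $x\in N$ and $C=Z_{G_0}(x)$. Then $\ell\nmid|A(x)|$, and $H^*(BC^\circ,\mathcal O)$ is free and concentrated in even degrees.*

*Proof.* Let $y\in T$ have $\ell$-power order, and put $\Phi_y=\{\alpha:\alpha(y)=1\}$. As $\ell$ is good, $\mathbb Z\Phi/\mathbb Z\Phi_y$ has no $\ell$-torsion. Hence $\Phi\cap\mathbb Q\Phi_y=\Phi_y$. The centralizer $Z_G(y)$ is connected, so it is a Levi subgroup.

Levi subgroups again have simply connected derived group, and $\ell$ is good for them. By induction, the centralizer of any finite abelian $\ell$-subgroup $F\subset G$ is a Levi subgroup $M$.

The group $\pi_0(Z(M))$ is a quotient of $\pi_0(Z(G))$. The latter has order prime to $\ell$, because $G$ is standard. So $F\subset Z(M)^\circ$.

If $F\subset C$, then $s\in M$ and $x\in\operatorname{Lie}M$, and hence $Z(M)^\circ\subset C$. Thus every finite abelian $\ell$-subgroup of $C$ lies in a torus of $C$.

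An element of order $\ell$ in $C/C^\circ$ would lift to an element of $\ell$-power order in $C$, so there is none. Borel's criterion [Bo] says that the classifying space of a compact connected Lie group has no $\ell$-torsion if all its elementary abelian $\ell$-subgroups lie in tori. Apply this to a maximal compact subgroup of $C^\circ$. The cohomology is then free, and it is even because the rational cohomology is even. ∎

For $\mathcal O[A(x)]$-lattices $V$ and $V'$, the Ext groups on the orbit of $x$ are
$$\big(H^*(BC^\circ,\mathcal O)\otimes V^*\otimes V'\big)^{A(x)}.$$
They are free and even, so (II) applies. Also $\mathcal O[A(x)]$ is a product of matrix algebras over $\mathcal O$. Its indecomposable lattices therefore correspond to $\operatorname{Irr}A(x)$.

By (I), the stalks of $\mathcal S$ are free and even. So are its costalks, because $Y$ is smooth and $\pi$ is proper. Thus $\mathcal S$ is a parity complex.

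Its indecomposable summands, up to shift, are parity sheaves $\mathcal E_p$ indexed by some set $P_\ell$ of pairs $p=(x,\rho)$. By (II) and (III),
$$K\otimes\mathcal E_p\cong\mathrm{IC}_p\oplus(\text{shifts of }\mathrm{IC}_{p'}\text{ with }p'<p).\tag{2}$$
In particular, $P_\ell\subset P(s,q)$.

The next argument is analogous to the use of parity sheaves for quiver Hecke algebras in [Ma].

**Proposition 4.2.** *The simple modules with central character $s$ are indexed as $L_p$, $p\in P(s,q)$, over $K$, and as $D_{p'}$, $p'\in P_\ell$, over $k$. The multiplicity $[\bar L_p:D_{p'}]$ is the total multiplicity of shifts of $\mathrm{IC}_p$ in $K\otimes\mathcal E_{p'}$.*

*Proof.* The algebra $E=R$ is finite over the central subalgebra $S^W$. By Proposition 3.3, the simple modules in question are those of the finite-dimensional graded algebras
$$\bar E_\Lambda=\Lambda\otimes E/S^W_{>0}E,\qquad\Lambda=K,\ k.$$

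For $p'\in P_\ell$, let $\varepsilon_{p'}\in E$ be a degree-zero idempotent projecting onto one shifted copy of $\mathcal E_{p'}$. Up to shift, the modules $E\varepsilon_{p'}$ are the distinct indecomposable graded projective $E$-modules. By graded Nakayama, the same holds for the modules $\bar E_k\varepsilon_{p'}$ over $\bar E_k$.

These remain indecomposable and pairwise non-isomorphic when the grading is forgotten [GG]. Their heads $D_{p'}$ are therefore all the simple $\bar E_k$-modules, and
$$\dim\varepsilon_{p'}V=[V:D_{p'}]$$
for every finite-dimensional $\bar E_k$-module $V$.

The same argument over $K$ indexes the simple modules $L_p$ by the summands $\mathrm{IC}_p$ of $K\otimes\mathcal S$. Decomposing $\varepsilon_{p'}$ into primitive idempotents over $K$ shows that $\dim\varepsilon_{p'}L_p$ is the total multiplicity of $\mathrm{IC}_p$ in $K\otimes\mathcal E_{p'}$. The rank of an idempotent on a lattice is unchanged by reduction, which finishes the proof. ∎

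By (2) and Proposition 4.2, both theorems hold for $G$ as soon as
$$|P_\ell|\ge|P(s,q)|.\tag{3}$$
In particular, it suffices to show that reduction is injective on the Grothendieck group of $H_K$-modules with central character $s$.

## 5. No parameter disappears

We use two further known results. The first concerns finite Hecke algebras.

**Theorem 5.1** (Geck [Ge], Geck–Rouquier [GR], Jacon [Ja]). *Let $W'$ be a finite Weyl group for which $\ell$ is good. For its Hecke algebra with parameter $q\ne1$, the decomposition matrix from $K$ to $k$ is unitriangular.*

Here is how this follows from the cited statements. By [Ge], in characteristic zero or good characteristic, the number of simple modules depends only on
$$e=\min\{i\ge2:1+q+\dots+q^{i-1}=0\}.$$
Since $q\ne1$, this is the multiplicative order of $q$, both in $k$ and in $K$. If $e=\infty$, both algebras are semisimple and the matrix is the identity.

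In general, let $\mathbf D_K$ and $\mathbf D_k$ be the decomposition matrices from the generic algebra. Then $\mathbf D_k=\mathbf D_K\mathbf A$, where $\mathbf A$ is the matrix in the theorem. Both specializations have a canonical basic set [GR], and the two sets coincide [Ja]. On those rows, ordered by Lusztig's $a$-function, $\mathbf D_K$ and $\mathbf D_k$ are both lower unitriangular. Hence so is $\mathbf A$. (The proof in [Ge] uses computer calculations in exceptional types.)

For the second result, let $G$ be semisimple and fix a Teichmüller square root of $q$. The algebra $H$ has its Iwahori–Matsumoto basis $T_w$, indexed by
$$\tilde W=X\rtimes W=W_{\rm aff}\rtimes\Omega,\qquad\Omega\cong X/\mathbb Z\Phi.$$
We consider two families of subalgebras, both defined over $\mathcal O$.

- For a set $J$ of simple roots, $H^J$ is generated by all $\theta_\lambda$ and the $T_i$ with $\alpha_i\in J$. It is the affine Hecke algebra of a Levi subgroup.
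- For a point $y$ of the closed fundamental alcove, its stabilizer in $\tilde W$ is $W_y\rtimes\Omega_y$. Here $W_y$ is the finite Weyl group generated by the affine simple reflections fixing $y$. The corresponding $T_w$ span a subalgebra $H^y=H(W_y)\rtimes\Omega_y$.

**Theorem 5.2** (He–Nie [HN1], [HN2]). *With $J$ running over the proper subsets of the simple roots,*
$$H_K=[H_K,H_K]+\sum_JH_K^J+\sum_yH_K^y.$$

Indeed, the cocenter is spanned by the images of the $T_w$ with $w$ of minimal length in its conjugacy class, and each image depends only on the class [HN2, §2]. If the image of $w$ in $W$ is not elliptic, then $T_w\in H^J+[H,H]$ for a proper $J$ [HN2, Theorem B]. If it is elliptic, then $w$ has a unique fixed point in $X\otimes\mathbb R$. Some minimal-length element of the class has its fixed point $y$ in the closed fundamental alcove [HN2, §5.1], and the corresponding basis element lies in $H^y$.

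The reduction of questions about traces to these two families is also the theme of [He]. We apply it to the kernel of the decomposition map.

**Proof of Theorems A and B.** We prove (U) for all $G$ with simply connected derived group and $\ell$ good, by induction on the semisimple rank. Tori are trivial. By Lemma 2.2, we may assume that $G$ is $GL_n$, or is simple, simply connected and not of type $A$.

Suppose $G=GL_n$. By [AM], over any algebraically closed field with $q\ne1$, the simple modules with central character $s$ are indexed by the aperiodic multisegments with support $s$. The Teichmüller embedding identifies these sets over $k$ and over $K$. So (3) holds.

Now suppose $G$ is simple and not of type $A$. Let $M$ be an integral combination of simple $H_K$-modules with central character $s$ whose reduction is zero. We show that $M=0$. We use throughout that reduction commutes with restriction to $\mathcal O$-subalgebras.

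*Step 1: $M$ vanishes on each proper $H^J$.* Let $W_J$ be the Weyl group of the Levi subgroup. Decompose by central character:
$$M|_{H^J}=\sum_{t\in W_J\backslash Ws}M_t.$$
Every $t$ is a Teichmüller point, so distinct $W_J$-orbits remain distinct modulo $\ell$. Hence each $M_t$ has zero reduction.

The Levi subgroup has smaller semisimple rank and simply connected derived group, and $\ell$ is good for it. By induction, its decomposition matrix at $t$ is invertible. Thus every $M_t$ is zero.

*Step 2: $M$ vanishes on each $H^y$.* The prime $\ell$ is good for $W_y$, which is the Weyl group of a subsystem of $\Phi$. Since $G$ is not of type $A$, only bad primes divide $|\Omega|$. So $\ell\nmid|\Omega_y|$.

By Theorem 5.1 and Lemma 2.1, the decomposition matrix of $H^y=H(W_y)\rtimes\Omega_y$ is invertible. The restriction $M|_{H^y}$ has zero reduction, so it is zero.

*Step 3: $M=0$.* The functional $h\mapsto\operatorname{tr}(h,M)$ vanishes on commutators. By Steps 1 and 2 and Theorem 5.2, it vanishes on all of $H_K$. The characters of distinct simple modules are linearly independent, and $K$ has characteristic zero. Hence $M=0$.

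So reduction is injective and (3) holds. This completes the induction, and Lemma 2.2(c) gives Theorem A.

For every standard group, (U) now gives $P_\ell=P(s,q)$. Theorem B follows from (2), Proposition 4.2 and the reduction at the end of §2. ∎

## 6. Consequences

**Corollary 6.1 ($p$-adic groups).** *Let $\mathsf G$ be a split reductive group over a nonarchimedean local field $F$ with residue cardinality $q$. Suppose its dual group $G$ has simply connected derived group. Let $\ell$ be good, with $\ell\nmid q(q-1)$. Then the irreducible smooth $k$-representations of $\mathsf G(F)$ with nonzero Iwahori-fixed vectors are indexed by*
$$\bigsqcup_{s\in T(k)/W}P(s,q\bmod\ell).$$

*Proof.* The pro-order of an Iwahori subgroup $\mathcal I$ is invertible in $k$. So $V\mapsto V^{\mathcal I}$ is given by an idempotent. It is therefore a bijection from these representations onto the simple modules of the Iwahori–Hecke algebra. After a choice of $q^{1/2}$, that algebra is $H_k(G,q)$. Apply Theorem B. ∎

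**Corollary 6.2 (uniform lifting).** *Suppose $G_{\rm der}$ is simply connected. There is a constant $\ell_0$, depending only on $\Phi$, such that for $\ell>\ell_0$ we have $\bar L_p\cong D_p$ for all $q\ne1$, all $s$ and all $p\in P(s,q)$.*

*Proof.* We may take $G$ standard. The definition of $R$ and the proof of Proposition 3.1 are valid over $\mathbb Z$. The resulting ring depends only on the subsets $\{\alpha:\alpha(s)=1\}$ and $\{\alpha:\alpha(s)=q\}$ of $\Phi$. So $R/S^W_{>0}R$ is a base change of one of finitely many finite $\mathbb Z$-algebras. By Burnside's theorem, their simple modules over $\overline{\mathbb Q}$ stay simple modulo all but finitely many primes. ∎

Finally, consider the affine $q$-Schur algebra of [LXY] formed over $k$,
$$\mathbf S_{\mathbf f}=\operatorname{End}_{H_k}\Big(\bigoplus_{\gamma\in\Lambda_{\mathbf f}}\mathbf x_\gamma H_k\Big).$$
Here $\Lambda_{\mathbf f}$ is a finite set of $W$-orbits of weights, and $\mathbf x_\gamma$ is the antisymmetrizer of the parabolic subgroup $W_\gamma$ attached to $\gamma$. Our $q$ is their $q^{-2}$.

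**Corollary 6.3 (affine $q$-Schur algebras).** *Assume the hypotheses of Theorem B, and suppose $\Lambda_{\mathbf f}$ contains a regular orbit. The simple $\mathbf S_{\mathbf f}$-modules not killed by the idempotent of that orbit are indexed by $\bigsqcup_{s\in T(k)/W}P(s,q)$. These are all the simple modules if no Poincaré polynomial of a group $W_\gamma$, $\gamma\in\Lambda_{\mathbf f}$, vanishes at $q$.*

*Proof.* The idempotent $\varepsilon$ of a regular orbit satisfies $\varepsilon\mathbf S_{\mathbf f}\varepsilon\cong H_k$, which gives the first assertion. Under the extra hypothesis, each $\mathbf x_\gamma$ is a nonzero multiple of an idempotent. Then $\bigoplus_\gamma\mathbf x_\gamma H_k$ is a progenerator, and $\mathbf S_{\mathbf f}$ is Morita equivalent to $H_k$. ∎

**On the hypotheses.** The condition on $\pi_1(G_{\rm der})$ in Theorem A cannot be dropped. Take $G=PGL_2$, $\ell=2$ and $s=1$. A one-dimensional module with $\theta_\alpha=1$ exists exactly when $2(q-1)=0$. So there is one simple module over $K$, of dimension two, while over $k$ there are two, given by $T_1=q$ and $T_1=-1$. We make no claim about bad primes or unequal parameters.
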